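\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\HH}{H}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Space Curves with the Expected Minimal Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that there is a constant $A$ such that, whenever
$A\le g\le \frac{\sqrt8}{3}d^{3/2}-Ad$, the Hilbert scheme $\HH(d,g)$ of space
curves has a generically smooth component of dimension $4d$ whose general curve
is smooth, connected and of maximal rank, and has a minimal free resolution
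without ghost terms. All graded Betti numbers of this curve are explicit
functions of $d$ and $g$. The upper bound is sharp up to the term $Ad$: no
curve with $g>\frac{\sqrt8}{3}d^{3/2}$ has a resolution of this shape. Earlier
results of this kind concerned genera growing at most linearly with the degree.

\noindent {\bf AMS Subject Classification.} 14C05, 14H50, 13D02.

\noindent {\bf Keywords.} Hilbert scheme, space curve, graded Betti numbers,
ghost term, maximal rank, unobstructedness, Horace method.
\end{abstract}

\section{Introduction and Main Results}

Let $\HH(d,g)$ be the Hilbert scheme of curves of degree $d$ and arithmetic
genus $g$ in $\PP^3$. A basic problem is to describe the equations and syzygies
of the general curve of a component. One expects a general curve to have as few
{\it ghost terms} as possible, that is, free summands common to two consecutive
terms of the minimal resolution of its ideal $I$. Kleppe \cite{K} proved a part
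of this for every component. If the resolution is written in Rao's form
\[
0\to L_4\to L_3\oplus F_2\to F_1\to I\to 0,
\]
where $L_4\to L_3$ is the last map in the resolution of the Rao module, then
$F_2$ and $F_1$ have no common summand for a generic curve. He also removed
certain ghost terms involving $L_4$ when the Rao module has a direct summand of
diameter one. In general the ghost terms involving $L_4$ and $L_3$ depend on
the structure of the Rao module, which may have large diameter.

In this paper we construct components on which all ghost terms vanish, for
nearly the whole range of $(d,g)$ in which the expected resolution is
numerically possible. Put
\[
p(v)=\binom{v+3}{3}-(dv+1-g),
\]
let $s$ be the largest integer such that $p(s-1)<0$, and put
\[
r=p(s+1)-4p(s),\qquad q=4p(s-1)-p(s-2).
\]
We write $x_+=\max\{x,0\}$ and $x_-=\max\{-x,0\}$.

\begin{theorem}\label{main}
There is a constant $A$ with the following property. If
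\begin{equation}\label{range}
A\ \le\ g\ \le\ \frac{\sqrt8}{3}\,d^{3/2}-Ad ,
\end{equation}
then $\HH(d,g)$ has a generically smooth irreducible component of dimension
$4d$ whose general curve $C$ is smooth, connected and of maximal rank,
satisfies $\HH^0(\sN_C(-2))=0$, and has the minimal free resolution
\begin{equation}\label{res}
0\to
\begin{matrix}R(-s-2)^{q_+}\\ \oplus\\ R(-s-3)^{-p(s-1)}\end{matrix}
\to
\begin{matrix}R(-s-1)^{r_-}\\ \oplus\\ R(-s-2)^{q_-}\end{matrix}
\to
\begin{matrix}R(-s)^{p(s)}\\ \oplus\\ R(-s-1)^{r_+}\end{matrix}
\to I(C)\to0 .
\end{equation}
\end{theorem}

In particular $I(C)$ is generated by its forms of least degree if and only if
$4p(s)\ge p(s+1)$. The upper bound in \eqref{range} cannot be improved, except
in the term $Ad$.

\begin{proposition}\label{sharp}
Suppose that, for some $s\ge1$, a curve $C$ lies on no surface of degree $s-1$
and $\sI_C$ is $(s+1)$-regular, as is the case in \eqref{res}. Then
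$g\le\frac{\sqrt8}{3}d^{3/2}$.
\end{proposition}

The closest earlier result is in a preprint of Ballico \cite{B}. It gives the
expected resolution for general nonspecial curves ($d\ge g+3$) apart from
finitely many pairs $(d,g)$, and indicates an extension to $g$ up to about
$2d$. We do not use it. Id\`a \cite{I} determined the generators of the ideal
of a general union of lines. The weaker property of maximal rank was proved for
general rational curves by Hirschowitz \cite{H}, for general nonspecial curves
by Ballico and Ellia \cite{BE}, and for Brill--Noether curves in every $\PP^n$
by Larson \cite{L2}. For genera of order $d^{3/2}$, Ellingsrud and Hirschowitz
\cite{EH} constructed curves with $\HH^0(\sN_C(-2))=0$, and Fl{\o}ystad
\cite{F} constructed curves with good cohomological properties. Ballico, Ellia
and Fontanari \cite{BEF} obtained curves of maximal rank for $g$ up to a small
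constant times $d^{3/2}$. We know of no earlier determination of the Betti
numbers throughout a range of this size.

Theorem~\ref{main} follows from a statement about four vector bundles.

\begin{theorem}\label{coh}
Under the assumption \eqref{range} there is a smooth connected curve $C$ of
degree $d$ and genus $g$ with $\HH^0(\sN_C(-2))=0$ such that each of the
sheaves
\[
\sI_C(s-1),\qquad \sI_C\otimes\Omega^2(s+2),\qquad
\sI_C\otimes\Omega^1(s+1),\qquad \sI_C(s)
\]
has $\HH^2=\HH^3=0$ and at most one of $\HH^0$, $\HH^1$ non-zero.
\end{theorem}

We use the Horace method on a quadric, and the embedded points which appear
when two skew branches collide, as in \cite{H} and \cite{HH1}. Three further
points make the method work in the range \eqref{range}.

First, the interpolation problem on the quadric is solved by filling twisted
cubics, on which $\Omega^1$ and $\Omega^2$ are direct sums of copies of one
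line bundle (Lemma~\ref{trace}). Second, one degeneration serves for all four
bundles. This matters because we have no distinguished component of $\HH(d,g)$
in which separate constructions could be compared. Third, each step can be
made to release one general point of $\PP^3$. After many steps these points
outweigh the curve, and the induction ends with the theorem of Hirschowitz and
Simpson on general points \cite{HS}. So no initial cases have to be checked.
The idea of avoiding initial cases by accumulating simple points is inspired by
\cite{AH}.

\subsection{Notations and terminology}

We work over ${\mathbb C}$ and put $R={\mathbb C}[X_0,\dots,X_3]$. The graded
Betti numbers $\beta_{j,v}$ of $I(C)$ are indexed so that $\beta_{1,v}$ counts
the generators of degree $v$. A coherent sheaf is {\it natural} if
$\HH^2=\HH^3=0$ and at least one of $\HH^0,\HH^1$ vanishes. This is an open
condition in flat families. An extension of natural sheaves
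${\mathcal F},{\mathcal F}'$ with $\chi({\mathcal F})\chi({\mathcal F}')\ge0$
is natural.

We fix a smooth quadric $Q$. Divisor classes on $Q$ are written $(a,b)$, with
$(a,b)\cdot(a',b')=ab'+a'b$, and $H=(1,1)$. The twisted cubics on $Q$ are the
smooth curves of class $(1,2)$ or $(2,1)$.

A smooth connected curve $C$ is {\it admissible} if $\HH^0(\sN_C(-2))=0$. Since
$\chi(\sN_C(-2))=0$, this is equivalent to $\HH^1(\sN_C(-2))=0$. In this case
$\HH^1(\sN_C)=0$, so $\HH(d,g)$ is smooth of dimension $4d$ at $(C)$. If
moreover $C$ is transversal to $Q$, the map $C\mapsto C\cap Q$ is \'etale at
$(C)$. So a general deformation of an admissible curve meets $Q$ in $2d$
general points.

\section{Preliminaries. Betti numbers and points on a quadric}

We consider the homogeneous bundles of rank three
\[
G_0=\sO^3,\qquad G_1=\Omega^2(3)=T(-1),\qquad G_2=\Omega^1(2),\qquad
G_3=\sO(1)^3 .
\]
They satisfy $c_1(G_i)=i$. Theorem~\ref{coh} says that $\sI_C\otimes G_i(s-1)$
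is natural for all $i$. The numbers $2\chi(G_i(k))$, for $i=0,1,2,3$, are
\begin{equation}\label{chiG}
\begin{gathered}
(k+1)(k+2)(k+3),\quad (k+1)(k+2)(k+4),\\
(k+1)(k+3)(k+4),\quad (k+2)(k+3)(k+4),
\end{gathered}
\end{equation}
and on $Q$ we have
\begin{equation}\label{chiQ}
\chi\big(G_i|_Q(x,y)\big)=3(x+1)(y+1)+i(x+y)+i^2 .
\end{equation}
The Euler sequence and Bott's formula give the following two facts.
\begin{itemize}
\item[$(a)$] On a twisted cubic, $G_i$ restricts to $\sO_{\PP^1}(i)^3$. On a
line or a smooth conic it restricts to a sum of line bundles of non-negative
degrees which differ by at most one.
\item[$(b)$] The bundle $G_i|_Q(-\epsilon_iH)$ has no cohomology, where
$\epsilon_0=\epsilon_2=1$ and $\epsilon_1=\epsilon_3=2$.
\end{itemize}

\begin{proof}[Proof (that Theorem~\ref{coh} implies Theorem~\ref{main})]
The conclusions of Theorem~\ref{coh} are open, so they hold for the general
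curve $C$ of a generically smooth component of dimension $4d$. As
$p(s-1)<0\le p(s)$, we have
\[
\HH^0(\sI_C(s-1))=\HH^2(\sI_C(s-1))=\HH^1(\sI_C(s))=0 .
\]
Hence $\sI_C$ is $(s+1)$-regular and $C$ has maximal rank. Moreover
$\beta_{j,v}=0$ unless $v=s+j-1$ or $v=s+j$. The Euler sequence and its
exterior square give exact sequences
\begin{gather*}
0\to\HH^0(\sI_C\otimes\Omega^1(s+1))\to I_s\otimes R_1\to I_{s+1}\to
\HH^1(\sI_C\otimes\Omega^1(s+1))\to0,\\
0\to\HH^0(\sI_C\otimes\Omega^2(s+2))\to I_s\otimes\Lambda^2R_1\to J\to
\HH^1(\sI_C\otimes\Omega^2(s+2))\to0,
\end{gather*}
where $J=\ker(I_{s+1}\otimes R_1\to I_{s+2})$. Compute the Betti numbers by the
Koszul complex. The outer terms of the first sequence have dimensions
$\beta_{2,s+1}$ and $\beta_{1,s+1}$. Those of the second have dimensions
$\beta_{3,s+2}$ and $\beta_{2,s+2}$. So one number in each pair is zero. The
Betti numbers are now determined by
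\[
\sum_v(\beta_{1,v}-\beta_{2,v}+\beta_{3,v})z^v=(1-z)^4\sum_{v\ge s}p(v)z^v .
\]
The right side equals $z^s\big(p(s)+rz+qz^2-p(s-1)z^3\big)$, which gives
\eqref{res}.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{sharp})]
For $v=s-1$ we have $p(v)=-h^1(\sI_C(v))\le0$. Hence $g\le dv-v^3/6$. The
maximum of this function for $v\ge0$ is attained at $v=\sqrt{2d}$ and equals
$\frac{\sqrt8}{3}d^{3/2}$.
\end{proof}

The next lemma allows the interpolation problem on $Q$ to contain a large set
of points in special position.

\begin{lemma}\label{trace}
Let $M$ be a divisor class on $Q$, let $Z_1,\dots,Z_m$ be distinct twisted
cubics on $Q$, and put $M_j=M-Z_1-\dots-Z_j$. Suppose that $M_m=(x_0,y_0)$
satisfies $2x_0-y_0\ge3$ and $2y_0-x_0\ge3$. Let
$W_0\subset Z_1\cup\dots\cup Z_m$ be a finite set which has, for each $j$, at
most $M_j\cdot Z_j$ points on $Z_j\setminus(Z_1\cup\dots\cup Z_{j-1})$. Let $W$
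be the union of $W_0$ and any number of general points of $Q$. Then
$\sI_{W/Q}\otimes G_i(M)$ is natural for every $i$.
\end{lemma}

\begin{proof}
A class $(x,y)$ is a sum of classes of twisted cubics if $3$ divides $x+y$,
$2x\ge y$ and $2y\ge x$. So we can write
\[
M_m+\epsilon_iH=Z_0+Z_{m+1}+\dots+Z_e ,
\]
where $Z_0$ is a general curve of class $(1,0)$, $(1,1)$ or $(1,2)$, and
$Z_{m+1},\dots,Z_e$ are general twisted cubics. Define $M_j$ as before for all
$j\le e$, with $M_0=M$, and put
\[
w_j=(M_{j-1}-Z_0)\cdot Z_j+i+1\qquad(1\le j\le e).
\]
Since $Z_j^2=4$ and $Z_0\cdot Z_j\le5$, we have $w_j\ge M_j\cdot Z_j$. For
$j>m$ we also have $w_j\ge4-3\epsilon_i+i+1\ge0$. So by adding general points
of the $Z_j$ we can enlarge $W_0$ to a set $W_1$, disjoint from $Z_0$, with
exactly $w_j$ points on $Z_j\setminus(Z_1\cup\dots\cup Z_{j-1})$ for all
$1\le j\le e$.

Restrict $\sI_{W_1/Q}\otimes G_i(M-Z_0)$ to $Z_1$, then restrict the kernel to
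$Z_2$, and so on. By $(a)$ each quotient is $\sO_{\PP^1}(-1)^3$. The last
kernel is $G_i|_Q(-\epsilon_iH)$. By $(b)$, the sheaf
$\sI_{W_1/Q}\otimes G_i(M-Z_0)$ therefore has no cohomology.

Now let $W_2$ be any finite set of general points of $Z_0$. Then
$\sI_{W_1\cup W_2/Q}\otimes G_i(M)$ has the same cohomology as
$G_i(M)|_{Z_0}(-W_2)$, and this bundle is natural by $(a)$. By semicontinuity
the lemma holds if $|W|\ge|W_1|$. For $W_2=\emptyset$ we get
$\HH^1=\HH^2=0$, and the same then holds for every subset of $W_1$. This proves
the lemma for $|W|<|W_1|$.
\end{proof}

\section{The inductive step}

Let $C'$ be an admissible curve of degree at least $3$, transversal to $Q$. Let
$D\subset Q$ be a nodal curve of class $(a,b)$, and suppose that
$\Gamma=C'\cap D$ consists of smooth points of $D$. Let $N'$ be a set of nodes
of $D$, and let $\tilde D$ be the partial normalization of $D$ at $N'$. We get
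an unramified map
\[
\varphi:X=C'\cup_\Gamma\tilde D\to\PP^3 .
\]

\begin{lemma}\label{smoothing}
Suppose that one of the following conditions holds.
\begin{itemize}
\item[$(i)$] The components of $D$ are smooth and rational, and $X$ is obtained
from $C'$ by attaching them successively, each at one point.
\item[$(ii)$] $\tilde D$ is smooth and connected of genus $n\ge1$, $a\ne b$,
$|\Gamma|=n$ and $\HH^0(\omega_{\tilde D}(-\Gamma))=0$.
\end{itemize}
Then $\varphi$ is the limit of a one-parameter family of embeddings of
admissible curves. The flat limit $Y$ of these curves satisfies
\[
Y\cap Q=D\sqcup\big((C'\cap Q)\setminus\Gamma\big),\qquad
(\sI_Y:\sI_Q)=\sI_{C'\cup N'} .
\]
Moreover every smooth curve of class $(a,1)$ on $Q$ with $a\ge2$ is admissible.
\end{lemma}

\begin{proof}
Let $\psi$ be an unramified map from a connected nodal curve, birational onto
its image, with normal bundle $\sN_\psi$. Call $\psi$ {\it smoothable} if
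$\HH^1(\sN_\psi)=0$ and its general deformation is the embedding of an
admissible curve. The space of stable maps is smooth at $\psi$ when
$\HH^1(\sN_\psi)=0$. So smoothability is constant in connected families of maps
with this vanishing.

If $\HH^1(\sN_\psi(-2))=0$, then $\psi$ is smoothable. Indeed $\sN_\psi$ is then
globally generated with $\HH^1=0$, so the nodes can be smoothed. For a nearby
map from a smooth curve we have $\HH^1(\sN(-x-x'))=0$ for any two points
$x,x'$, so its general deformation is injective.

We use the description of $\sN_\psi$ in \cite{HH2}, \S3. Its restriction to a
subcurve is the normal bundle of that subcurve, with a simple pole allowed in
the direction of the other branch at each point of attachment. A section of
$\sN_\psi$ has such a pole on one branch of a node if and only if it has one on
the other branch.

$(i)$ It suffices to show that a smoothable map remains smoothable when a
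smooth rational curve $Z$ is attached at one point $x$. The vanishing of
$\HH^1(\sN_\psi)$ is preserved, because $\HH^1(\sN_Z(-x))=0$. So we may deform
the given map to an admissible curve, move $x$ and $Z$ to general position, and
degenerate $Z$ to a chain of lines. By induction on the number of lines, we are
reduced to attaching a general line at a general point of an admissible curve
of degree at least $3$. This preserves the vanishing of $\HH^1(\sN(-2))$, by
\cite{L1}, \S5.

$(ii)$ The normal bundle of $\tilde D\to Q$ is $\omega_{\tilde D}(2)$. So the
normal bundle of $\tilde D\to\PP^3$ lies in an exact sequence
\begin{equation}\label{ext}
0\to\omega_{\tilde D}\to\sN_{\tilde D}(-2)\to\sO_{\tilde D}\to0 .
\end{equation}
This is induced by $0\to T_Q(-2)\to T(-2)|_Q\to\sO_Q\to0$, where
$T_Q(-2)\cong\Omega^1_Q$. Hence the class of \eqref{ext} in
$\HH^1(\omega_{\tilde D})={\mathbb C}$ is the intersection number of $D$ with a
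fixed element of $\HH^1(\Omega^1_Q)$. This number is non-zero for a line, where
$\sN(-2)=\sO(-1)^2$. It is zero for a conic, where $\sN(-2)$ has a section. So
it is a non-zero multiple of $a-b$, and \eqref{ext} does not split. For a
smooth curve of class $(a,1)$ with $a\ge2$, this proves the last statement of
the lemma.

Since $C'$ is transversal to $Q$, we also have
\[
0\to\omega_{\tilde D}\to\sN_\varphi(-2)|_{\tilde D}\to
\sO_{\tilde D}(\Gamma)\to0 .
\]
Let $\sigma$ be a section of $\sN_\varphi(-2)$. By Riemann--Roch
$h^0(\sO_{\tilde D}(\Gamma))=1$, so $\sigma$ has no poles on $\tilde D$. As
\eqref{ext} does not split, $\sigma|_{\tilde D}$ is a section of
$\omega_{\tilde D}$. Also $\sigma$ has no poles on $C'$, so $\sigma|_{C'}=0$ by
admissibility. Then $\sigma|_{\tilde D}$ vanishes on $\Gamma$, and $\sigma=0$.
Since $\chi(\sN_\varphi(-2))=0$, the map $\varphi$ is smoothable.

It remains to compute $Y$. Outside $N'$ it is the reduced curve $C'\cup D$, and
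the formulas are clear. Near a point of $N'$ the total space of the family is
the union of two smooth surfaces in a smooth fourfold, meeting only at that
point. Its ideal is the product of the ideals of the two surfaces. So in
suitable local coordinates with $Q=\{z=0\}$, the ideal of $Y$ is
$(x,z)(y,z)=(xy,xz,yz,z^2)$. Its restriction to $Q$ is $(xy)$, and its quotient
by $z$ is $(x,y,z)$.
\end{proof}

The points of $N'$ become isolated points in the residual problem. We include
them in the induction as follows.

\begin{definition}\rm
A {\it cluster} for a curve $C$ is a finite set $N\subset Q\setminus C$ of one
of two kinds.

A {\it plain cluster} is a set of points, possibly empty, on a twisted cubic of
class $(1,2)$. This cubic is its {\it carrier}.

A {\it tree cluster} is obtained from a nodal curve $D\subset Q$, its
{\it carrier}, which is a union of twisted cubics $Z_1,\dots,Z_m$ and of at
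most two lines of class $(1,0)$. For some $n$ with $1\le n\le m$, each of
$Z_1,\dots,Z_n$ passes through a chosen transversal point of $C\cap Q$. These
$n$ points are smooth points of $D$ and are called the {\it feet}. On every
other component of $D$ we choose one of its intersection points with $Z_1$. The
cluster consists of the nodes of $D$ which were not chosen.

A {\it state} $S$ consists of a {\it level} $k$, integers $d,g$ and $f\ge0$,
and a type of cluster. The type specifies the number $\nu$ of points and, for a
tree cluster, also $n$ and the classes of the components. The state is
{\it good} if there are an admissible curve $C$ of degree $d$ and genus $g$, a
cluster $N$ of this type, and a set $\Pi$ of $f$ further points, such that
$\sI_{C\cup N\cup\Pi}\otimes G_i(k)$ is natural for $i=0,1,2,3$.
\end{definition}

A twisted cubic on $Q$ can be moved so as to follow a moving point. So the
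carrier follows every small deformation of $C$. In a good state we may
therefore assume that $C\cap Q$ consists of general points, that the carrier is
general among those through the feet, and that $\Pi$ is general in $\PP^3$. The
Euler characteristics of the four sheaves are
\begin{equation}\label{chiS}
\chi_i(S)=\chi(G_i(k))-(3k+i)d-3(1-g+\nu+f).
\end{equation}

A {\it step} leads from a state $S$ of level $k$ to a state $S'$ of level
$k-2$, with invariants $d',g',f',\nu'$ and $f'\le f$. It is described by a
class $(a,b)$ and an integer $n$, where $t:=a+b=d-d'$. There are three kinds.
\begin{itemize}
\item {\it Tree step.} The cluster of $S'$ is a tree cluster with carrier of
class $(a,b)$ and $n$ feet, and $g'=g$.
\item {\it Nodal step.} The cluster of $S'$ is plain, $2\le b<a$, $2\nu'\le b$,
$n=(a-1)(b-1)-\nu'$ and $g'=g-2n+1$.
\item {\it Leaf step.} The cluster of $S'$ is empty, $b=1$, $a\ge2$, $n=1$ and
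$g'=g$.
\end{itemize}
In all cases $g-g'+\nu'=ab-t+n$. Put
\[
(x,y)=(k-a,k-b),\qquad w=2d'-n+\nu+f-f' .
\]
Then \eqref{chiQ} and \eqref{chiS} give
\begin{equation}\label{tau}
\tau_i:=\chi_i(S)-\chi_i(S')=3(x+1)(y+1)+i(x+y)+i^2-3w .
\end{equation}
The step is {\it permissible} if the following conditions hold.
\begin{itemize}
\item[(P1)] $d'\ge3$, and $2d'-n$ is at least the number of feet of the cluster
of $S$. A plain cluster has no feet.
\item[(P2)] Let $(x_0,y_0)$ be $(x,y)$ minus the class of the carrier of $S$.
Then $2x_0-y_0\ge5$ and $2y_0-x_0\ge5$. If the cluster of $S$ is plain, then
also $\nu\le x_0+y_0$.
\item[(P3)] For each $i$, the number $\tau_i$ lies in the closed interval with
end points $0$ and $\chi_i(S)$.
\end{itemize}
After a nodal step with $\nu'\ge1$ we may {\it release a point}. This means
that we replace $S'$ by the state $S'_+$ which has $\nu'-1$ and $f'+1$ in place
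of $\nu'$ and $f'$. The numbers $\chi_i$ do not change.

\begin{proposition}\label{step}
Let a permissible step lead from $S$ to $S'$. If $S'$ is good, or if the step
is nodal and $S'_+$ is good, then $S$ is good.
\end{proposition}

\begin{proof}
We first choose $C'$, $N'$, $\Pi'$, and a curve $D$ of class $(a,b)$ through a
set $\Gamma\subset C'\cap Q$ of $n$ points. They will be such that all
$\sI_{C'\cup N'\cup\Pi'}\otimes G_i(k-2)$ are natural, $C'\cap Q$ is general,
and Lemma~\ref{smoothing} applies. For a tree step, $D$ is the carrier of $N'$
and $\Gamma$ is the set of feet. For a leaf step, $D$ is a general curve of
class $(a,1)$ through one point of $C'\cap Q$.

Consider a nodal step. If $S'_+$ is good, choose a smooth quadric containing
the carrier and one of the $f'+1$ general points. Move this quadric to $Q$ by a
projective transformation. As the $G_i$ are homogeneous, in either case we
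obtain natural sheaves for a configuration with $\nu'$ points $N'$ on $Q$ and
$f'$ further points. After a deformation, $N'$ and $C'\cap Q$ together are
general points of $Q$.

The line bundle $\sO_Q(a,b)$ is $b$-jet ample and $2\nu'\le b$. So the curves
of class $(a,b)$ singular at $N'$ form a linear system of dimension
$(a+1)(b+1)-1-3\nu'\ge n$, whose general member has nodes at $N'$ and is smooth
elsewhere. That member is irreducible, because a reducible nodal curve of this
class has at least $b$ nodes. Its geometric genus is $n\ge1$. Take for $D$ a
general member through $n$ points $\Gamma$ of $C'\cap Q$. Since $\Gamma$ is
general in $Q$, the curve $D$ is general in the system and $\Gamma$ is general
on $D$. So condition $(ii)$ of Lemma~\ref{smoothing} holds.

Next choose a general cluster $N$ of the type prescribed by $S$, with its feet
in $(C'\cap Q)\setminus\Gamma$. This is possible by (P1). Choose also a set
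$\Pi''$ of $f-f'$ general points of $Q$. Put
\[
W=\big((C'\cap Q)\setminus\Gamma\big)\cup N\cup\Pi'' .
\]
This is a set of $w$ points, disjoint from $D$.

We apply Lemma~\ref{trace} with $M=(x,y)$, taking for the $Z_j$ the cubics of
the carrier $D_0$ of $N$, and for $W_0$ the union of $N$ and its feet. The
other points of $W$ are general. For a tree cluster, every point of $W_0$ lies
on one of the cubics, since the lines are disjoint. At most
$(D_0-Z_1-\dots-Z_j)\cdot Z_j+1$ of these points lie on $Z_j$ and on no earlier
cubic. So for both kinds of cluster, (P2) implies the hypotheses of the lemma.
Hence $\sI_{W/Q}\otimes G_i(x,y)$ is natural. Its Euler characteristic is
$\tau_i$.

Take the family of admissible curves given by Lemma~\ref{smoothing}, with flat
limit $Y$. These curves have degree $d$ and genus $g$. The feet of $N$ are
transversal points of $C'\cap Q$ outside $D$. So $N$ moves with the family as a
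cluster of the prescribed type. For $Y_0=Y\cup N\cup\Pi'\cup\Pi''$ we have the
exact sequence
\[
0\to\sI_{C'\cup N'\cup\Pi'}\otimes G_i(k-2)\to\sI_{Y_0}\otimes G_i(k)\to
\sI_{W/Q}\otimes G_i(x,y)\to0 .
\]
The outer sheaves are natural, and $\chi_i(S')\,\tau_i\ge0$ by (P3). So the
middle sheaf is natural, and we conclude by semicontinuity.
\end{proof}

Call a state {\it centred} if $\chi_0(S)\le0\le\chi_3(S)$. For a state we write
\[
\kappa=\sqrt{2d},\qquad \theta=2d/k^2,\qquad E=k^2-2d .
\]
In all our states $d$ and $\nu$ are at most $k^2$. By \eqref{chiG} and
\eqref{chiS} we have $\chi_{i+1}-\chi_i=E/2+O(k)$. So a centred state satisfies
\begin{equation}\label{balance}
\frac{k^3}{6}-kd+g-f=O(k^2).
\end{equation}
An index $i$ for which $|\chi_i(S)|$ is minimal will be called {\it critical}.
The next lemma reduces (P3) to a single equation.

\begin{lemma}\label{signs}
Let $S$ be centred, with $k$ large and $E\ge k^{3/2}$, and let $i$ be critical.
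Suppose that a step has $1\le x,y\le k$, that $|\tau_i|\le2$, and that $\tau_i$
lies between $0$ and $\chi_i(S)$. Then {\rm (P3)} holds and $S'$ is centred.
\end{lemma}

\begin{proof}
For $l\ne i$, the number $\chi_l(S)$ has the sign of $l-i$, and
$|\chi_l(S)|\ge E/4-O(k)$. By \eqref{tau}, $\tau_l$ also has the sign of $l-i$,
and $\tau_l=O(k)$. This gives (P3). Then each $\chi_l(S')$ lies between $0$ and
$\chi_l(S)$, so $S'$ is centred.
\end{proof}

The induction will end with the following states.

\begin{lemma}\label{base}
Let $S$ be a centred state with empty cluster, $g=0$, $3\le d\le k/4$ and
$k\equiv1\pmod3$. If $k$ is large, then $S$ is good.
\end{lemma}

\begin{proof}
Take a smooth curve $C\subset Q$ of class $(d-1,1)$. It is admissible by
Lemma~\ref{smoothing}. Put $w$ general points on $Q$ and $f'=f-w$ general
points in $\PP^3$, and restrict to $Q$. By Lemma~\ref{trace} the sheaves on $Q$
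are natural. Their Euler characteristics $\tau_l$ are given by the right side
of \eqref{tau}, with $(x,y)=(k-d+1,k-1)$.

The residual sheaves have Euler characteristics
$\chi_l(S)-\tau_l=\chi(G_l(k-2))-3f'$. These are divisible by $3$, by
\eqref{chiG}. So for a critical index $i$ we can choose $w$ such that
$|\tau_i|\le2$ and $\tau_i$ lies between $0$ and $\chi_i(S)$. As in
Lemma~\ref{signs}, (P3) follows. Here $w$ is positive of order $k^2$, and
$f'=k^3/6+O(k^2)$ by \eqref{balance}.

The theorem of Hirschowitz and Simpson \cite{HS} says that for a sufficiently
large number of general points of $\PP^3$, the restriction maps from
$\HH^0(\Omega^j(v))$ to the sum of the fibres at the points have maximal rank
for all $j$ and $v$. So the residual sheaves are natural. Hence $S$ is good.
\end{proof}

\section{The minimal resolution of the general curve}

We now prove Theorem~\ref{coh}. Starting from the given $(d,g)$, we construct a
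chain of permissible steps and releases which ends in a state of
Lemma~\ref{base}. By Proposition~\ref{step} the first state is then good.

We fix a small constant $\delta>0$, then a large constant $B$, and then take
$A$ large. Constants implied by $O(\cdot)$ are absolute. We shall see that all
levels in the chain are as large as we please once $A$ and $B$ are large.

The first state has level $k=s-1$, empty cluster and $f=0$. It is centred,
since $\chi_0=3p(s-1)$ and $\chi_3=3p(s)$. For $0\le v\le2\kappa$ we have
\[
p(v)=\frac{(v-\kappa)^2(v+2\kappa)}{6}-\Big(\frac{\kappa^3}{3}-g\Big)+O(d),
\]
and $p(v)>0$ for $v\ge2\kappa$. By \eqref{range}, $\kappa^3/3-g\ge Ad$. So for
large $A$ we have $\kappa+2B\sqrt\kappa\le k\le2\kappa$, and therefore
\begin{equation}\label{E}
E\ge Bk^{3/2}.
\end{equation}

In each step, $i$ denotes a critical index. We choose $\tau_i=0$, with one
exception in Stage 3. By \eqref{tau}, this requires only that $3$ divide
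$i(2k-t)+i^2$ and that $w$ have the right value. We say that $t$ {\it fits} if
the divisibility holds. Among any three consecutive integers, at least one
fits. We shall always have $E\ge k^{3/2}$. So by Lemma~\ref{signs}, (P3) holds
and all states are centred. We put $u=a-b$, so that $u\equiv t\pmod2$.

\medskip
{\it Stage 1. Raising $\theta$ to $3/5$.} As long as $\theta<3/5$ we use tree
steps with $f'=f=0$. The genus is constant, and by \eqref{balance}
\[
\theta=\frac13+\frac{2g}{k^3}+O(1/k).
\]
So the stage ends, and during it $k^3\ge g\ge A$.

Assume inductively that $\nu\le0.19k^2$. The equation $\tau_i=0$ reads
\[
n=2d+\nu-\Big(k-\frac t2\Big)^2+\frac{u^2}{4}+\ell(t),
\]
where $\ell(t)=O(k)$ is an affine function of $t$ with bounded slope. First
take $u\in\{0,1\}$, and let $t<k$ be the largest fitting value for which the
right side is at most $0$. The right side is then at least $-4k$. Now increase
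$u$ by $2$ at a time. Each increase from $u$ to $u+2$ adds $u+1$ to $n$. At the
first positive value of $n$ we have $1\le n\le u\le5\sqrt k$.

For this choice, $a$ and $b$ are $\alpha k+O(\sqrt k)$, where
\[
\alpha=1-\sqrt{\theta+\nu/k^2},\qquad 0.11\le\alpha\le0.423 .
\]
Write $t=3m+\lambda$ with $0\le\lambda\le2$. Since $n$ and $u$ are much smaller
than $m$, there is a tree cluster with $m$ cubics, $\lambda$ lines, $n$ feet
and carrier of class $(a,b)$. It has $\nu'=ab+O(k)\le0.19(k-2)^2$ points.

Condition (P1) is clear. The carrier of $S$ is either a single cubic or the
curve of the preceding step. So $x_0,y_0\ge k/10$ and $x_0-y_0=O(\sqrt k)$,
which gives (P2).

If this stage is non-empty, it ends with $\theta=3/5+O(1/k)$. Its last step has
$\alpha\le0.23$, so the final cluster has $\nu\le0.06k^2$.

\medskip
{\it Stage 2. Releasing points.} We now use nodal steps with $f'=f$. The
equation $\tau_i=0$ reads
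\begin{equation}\label{nodal}
\nu'=\Big(k-\frac t2\Big)^2+\Big(\frac t2\Big)^2-\frac{u^2}{2}-2d-\nu+\ell(t),
\end{equation}
with another affine function $\ell(t)=O(k)$ of bounded slope. For bounded $u$
the right side has two zeros,
\begin{equation}\label{roots}
t=k\Big(1\pm\sqrt{2(\theta+\nu/k^2)-1}\Big)+O(1).
\end{equation}
We shall have $\theta\ge3/5$ throughout. So the derivative of the right side at
these zeros has absolute value between $0.4k$ and $k+O(1)$. We use the smaller
zero if $\theta<5/8$, and the larger one if $\theta\ge5/8$.

Choose a fitting $t$ within $O(1)$ of this zero, and $u\in\{1,2\}$, such that
the right side of \eqref{nodal} lies between $1$ and $4k$. Now increase $u$ by
$2$ at a time, as long as the right side stays positive. Each increase from $u$
to $u+2$ subtracts $2u+2$. We end with
\[
1\le u\le3\sqrt k,\qquad 1\le\nu'\le2u+2\le7\sqrt k .
\]
As $b\ge k/5$, this defines a nodal step.

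We check (P1) and (P2). Since $\tau_i=0$, we have $w\ge xy$, so
$2d'-n\ge xy-\nu$.
\begin{itemize}
\item If the cluster of $S$ is a tree cluster, this is the first step after
Stage 1, and the smaller zero is used. Then $x,y\ge0.71k$ and
$x_0,y_0\ge0.4k$, while $x_0-y_0=O(\sqrt k)$ and $\nu\le0.06k^2$. Both
conditions follow.
\item Otherwise $\nu\le8\sqrt k$. By \eqref{roots},
$(x+y)/2\ge E/(2k)-O(1)$. Since $|x-y|\le3\sqrt k$, both conditions follow from
\eqref{E} when $B$ is large.
\end{itemize}

It remains to follow $\theta$ and $E$. Put $\omega=E/k^2=1-\theta$. If
$\theta\ge5/8$, then $1-\sqrt{1-2\omega}\le\frac43\omega$, and hence
\[
E'=E-4k+4+2t=E-2k\big(1-\sqrt{1-2\omega}\big)+O(1)\ge E\Big(1-\frac{2.9}{k}\Big).
\]
So \eqref{E} is preserved, and $\theta$ decreases. As \eqref{E} forces
$k\ge B^2$, a run of such steps must end at a large level. If instead
$3/5\le\theta<5/8$, then \eqref{E} is trivial. In this case $t\le k$, and
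\[
\theta'-\theta=\frac{4\theta k-2t}{k^2}+O(1/k^2)\ge\frac1{3k}.
\]
So $\theta$ reaches $5/8$ before the level is halved. Each step changes
$\theta$ by $O(1/k)$. We therefore reach a large level $k_2$ from which on our
rule keeps $\theta=5/8+O(1/k)$.

From level $k_2$ on, we release a point after every step. Then $f=(k_2-k)/2$,
and by \eqref{balance}
\[
g=f+\frac7{48}k^3+O(k^2).
\]
The constant $\frac{1-\delta}{3}(5/8)^{3/2}-\frac7{48}$ is positive for small
$\delta$. We stop at the first level $K$ at which $f/K^3$ is at least this
constant. Then $K$ is of order $k_2^{1/3}$, so it is large. At this level
$\kappa$ and $g$ have the values
\begin{equation}\label{start3}
\kappa_1=\sqrt{5/8}\,K+O(1),\qquad g=(1-\delta)\frac{\kappa_1^3}{3}+O(K^2).
\end{equation}

\medskip
{\it Stage 3. Removing the curve.} From now on we put general points into the
quadric. The equation for $\tau_i$ is solved by choosing $f'$, and it gives
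\begin{equation}\label{use}
f-f'=xy+n-\kappa^2+O(K).
\end{equation}
We first describe the steps, and then check that they are permissible.

$(a)$ Put $\beta=1-\delta/2$. Use nodal steps with $\nu'=0$ and
$b=\lfloor\beta\kappa\rfloor$, choosing $u\in\{1,2,3\}$ so that $t$ fits.
Continue as long as $g'\ge0$. Each step lowers $\kappa$ by
$2\beta+O(1/\kappa)$, and lowers $g$ by $2\beta^2\kappa^2+O(\kappa)$. So by
\eqref{start3} we have throughout
\begin{equation}\label{invariant}
g=\frac{\beta\kappa^3}{3}-\frac{\delta\kappa_1^3}{6}+O(K^2),\qquad
k-\kappa=\big(1-\sqrt{5/8}\big)K+O(\delta K).
\end{equation}
In particular $\kappa\ge\delta^{1/3}K/2$ while $g\ge0$. These steps end with
$g=O(K^2)$ and $\kappa\le\delta^{1/3}K$.

$(b)$ Make two more nodal steps with $\nu'=0$ and fitting $u\in\{1,2,3\}$, now
taking $b\le\beta\kappa$ as large as possible subject to $g'\ge0$. Omit a step
if there is no such $b\ge2$. Each step replaces $g$ by $O(\sqrt g)$ plus a
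bounded term. So afterwards $g=O(\sqrt K)$.

$(c)$ A nodal step with $(a,b)=(3,2)$ and $\nu'=1$ lowers $g$ by one. After
releasing the point, the cluster is empty again. If $|\chi_i(S)|\ge2$, we can
choose $f'$ so that $\tau_i$ satisfies the hypothesis of Lemma~\ref{signs},
whatever its residue modulo $3$. If $|\chi_i(S)|\le1$, we first insert leaf
steps with fitting $t\in\{3,4,5\}$ and $\tau_i=0$. The index $i$ stays
critical, and after at most two such steps $t=5$ fits. In this way we reach
$g=0$ in $O(\sqrt K)$ steps.

$(d)$ As long as $d>K/40$, use leaf steps with fitting $t=K/50+O(1)$. Since
$d\le\delta^{2/3}K^2$, there are $O(\delta^{2/3}K)$ of them. Finally make at
most two leaf steps with fitting $t\in\{3,4,5\}$, so as to reach a level
$k\equiv1\pmod3$.

We have $1-\sqrt{5/8}>1/5$. So for small $\delta$, \eqref{invariant} and the
above counts of steps show that throughout this stage
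\[
k-\kappa\ge K/6,\qquad \kappa^3/3-g=O(\delta K^3).
\]
In particular $E\ge K^2/36$. By \eqref{balance},
\[
f=\frac{(k-\kappa)^2(k+2\kappa)}{6}-\Big(\frac{\kappa^3}{3}-g\Big)+O(K^2)>0
\]
in every state, provided that $\delta$ is small. The right side of \eqref{use}
is also positive. Indeed in $(a)$ it equals $(k-\kappa)^2+O(\delta K^2)$. In
$(b)$, $(c)$ and $(d)$ we have $x,y\ge K/7$ and $\kappa^2\le\delta^{2/3}K^2$.
So $0\le f'\le f$ in every step.

Condition (P1) holds in $(a)$ and $(b)$ because
$n\le\beta^2\kappa^2+O(\kappa)$. It holds in $(c)$ and $(d)$ because $n=1$ and
$d'\ge K/250$. All clusters of this stage are plain, with $\nu=O(\sqrt K)$.
Moreover $x,y\ge K/7$ and $|x-y|\le K/40$. So (P2) holds as well.

The last state is centred and has empty cluster. It satisfies $g=0$,
$k\equiv1\pmod3$ and $3\le d\le K/40\le k/4$. By Lemma~\ref{base} it is good.
By Proposition~\ref{step} the first state is good. This proves
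Theorem~\ref{coh}, and hence Theorem~\ref{main}. \qed

\begin{remark}\rm
For $d\ge g+3$ the Hilbert scheme of smooth connected space curves is
irreducible \cite{Ein}. So in that part of the range \eqref{range},
Theorem~\ref{main} describes the general nonspecial curve, in agreement with
\cite{B}. For larger $g$ we do not claim that the component is unique, or that
it is the Brill--Noether component when the latter exists. We have not computed
$A$.
\end{remark}

Two regions are not covered by our argument. The first is $g<A$, where Stage 1
does not end at a large level; for large $d$ this is the case treated in
\cite{B}. The second is the strip of width $O(d)$ below the bound of
Proposition~\ref{sharp}. There the class $(x,y)$ in Stage 2 is too small to
absorb the preceding cluster. This leaves the following problem.

\medskip
{\it Question.} Let $d$ be large, and suppose that $g\ge0$ and that $p(v)<0$
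for some $v\ge1$. Is there always an unobstructed smooth connected curve of
degree $d$ and genus $g$ with the minimal resolution \eqref{res}?

\end{document}
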